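\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{times}
\title{Arithmetic circuits as certificates for\\ second-order cone programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\leq\leqslant
\let\geq\geqslant
\let\eps\varepsilon
\renewcommand*\P{\ensuremath{\mathrm{P}}}
\newcommand*\NP{\ensuremath{\mathrm{NP}}}
\newcommand*\coNP{\ensuremath{\mathrm{coNP}}}
\newcommand*\BPP{\ensuremath{\mathrm{BPP}}}
\newcommand*\PP{\ensuremath{\mathrm{PP}}}
\newcommand*\PSPACE{\ensuremath{\mathrm{PSPACE}}}
\newcommand*\AC{\ensuremath{\mathrm{AC}_{\geq}}}
\newcommand*\SDFP{\ensuremath{\mathrm{SDFP}}}
\newcommand*\SDFPtwo{\ensuremath{\mathrm{SDFP}_2}}
\newcommand*\MSDFPtwo{\ensuremath{\mathrm{MSDFP}_2}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
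\def\RR{\mathbb R}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\Rc{\mathcal R}
\def\Sc{\mathcal S}
\def\one{\mathbf 1}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{st}{Statement}

\begin{document}
\maketitle

\begin{abstract}
Tarasov and Vyalyi reduced the comparison of numbers given by arithmetic
circuits (the problem $\AC$, also known as PosSLP) to exact semidefinite
feasibility. They asked whether, conversely, semidefinite feasibility is in
$\NP^{\AC}$. We strengthen their reduction and prove the converse for programs
with blocks of order two, that is, for second-order cone programs.

First, every language in $\P^{\AC}$ is many-one reducible to the feasibility of
such programs.

Second, every strictly feasible program of this kind has a solution computed by
an arithmetic circuit of polynomial size.

Third, exact second-order cone feasibility lies in
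$\NP^{\AC}\cap\coNP^{\AC}$. So it belongs to \NP{} if and only if $\AC$ does,
and its mixed 0/1 version is complete for $\NP^{\AC}$.

For larger blocks the converse remains open.
\end{abstract}

A feasible system of linear inequalities has a solution that can be written
with polynomially many bits. This is why linear programming was known to be in
$\NP\cap\coNP$ well before it was known to be in \P. Convex quadratic
inequalities lack this property. Their solutions may all be doubly
exponentially large, or irrational, or confined to a doubly exponentially small
region. Binary notation is then useless for certificates, and one may ask
whether another notation does better.

For the semidefinite feasibility problem (\SDFP), Porkolab and
Khachiyan~\cite{PKh} proved doubly exponential bounds on solutions.
Ramana~\cite{Ra} reduced the complement of \SDFP{} to \SDFP. Pataki and
Touzov~\cite{PT} explained how large solutions arise and studied their
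representation in polynomial space. Hu~\cite{Hu} recently gave an exact dual for
second-order cone programs that stays within this class. These results do not
put either feasibility problem in \NP.

Tarasov and Vyalyi~\cite{TV} proposed to represent numbers by arithmetic
circuits. Their main theorem reduces the comparison of two such numbers, the
problem $\AC$, to \SDFP. They also proved $\AC\in\PSPACE$ and asked whether
$\SDFP\in\NP^{\AC}$. Allender, B\"urgisser, Kjeldgaard-Pedersen and
Miltersen~\cite{ABKM} studied the same comparison problem under the name PosSLP.
They showed that $\P^{\AC}$ is the Boolean part of constant-free polynomial time
over the reals and that it lies in the counting hierarchy. Bodirsky, Loho and
Skomra~\cite{BLS} added a second lower bound for \SDFP{} by reducing stochastic
games to it. The best upper bounds known to us are in a recent preprint of
Meiburg~\cite{Mei}:
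\begin{equation}\label{known}
  \AC\in\BPP^{\PP},\qquad \SDFP\in\BPP^{\PP^{\PP}}.
\end{equation}

Here we study the problem \SDFPtwo, in which the matrices are block diagonal
with blocks of order at most two. It is equivalent to exact second-order cone
feasibility and includes all systems of convex quadratic inequalities. We know
of no earlier upper bound for it better than the one for \SDFP. We prove that
\[
  \SDFPtwo\ \text{ is hard for }\ \P^{\AC}
  \quad\text{and belongs to}\quad \NP^{\AC}\cap\coNP^{\AC}.
\]
Thus \SDFPtwo{} and $\AC$ have the same power as oracles for \NP, and the
reduction of~\cite{TV} becomes an equivalence up to nondeterminism. The upper
bound needs no constraint qualification and no assumption on conditioning.
Together with~\eqref{known}, it moves \SDFPtwo{} from the third level of the
counting hierarchy to the second.

The main work is to find a short circuit for a solution. Newton's method yields
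exponentially many digits in polynomially many operations, a fact used in this
setting in~\cite{Tiw,ABKM}. But it needs a starting point, which here may itself
require exponentially many correct digits. Following the central path does not
provide one quickly, because that path can have exponentially many
turns~\cite{ABGJ}. We instead hard-wire into the circuit a rough scaling of the
analytic centre. After this only linearly many scales are troublesome, and
between them an explicit correction step converges superlinearly. The idea of
taking long steps across ranges of scales in which a subspace nearly splits
comes from the interior point methods for linear programming of Vavasis and
Ye~\cite{VY} and of Allamigeon, Dadush, Loho, Natura and V\'egh~\cite{ADLNV}.

We do not settle the question of~\cite{TV} for blocks of order three or more.
For general \SDFP{} we improve only the reduction.

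Section~\ref{defs} contains the definitions and the statements of the results.
The reductions are in Section~\ref{red}. Section~\ref{short} constructs the
circuits, and Section~\ref{cert} turns them into certificates.
Section~\ref{open} lists what remains open.

\section{Circuits and programs with small blocks}\label{defs}

A \emph{circuit} is a sequence of assignments that starts with the constant~1.
Each further assignment applies one of $+,-,\cdot,/$ to earlier values, and
division by zero is not allowed. The \emph{size} of a circuit is its number of
operations. A circuit \emph{represents} a vector if all coordinates of the
vector occur among its values. The last value of a circuit $\Sc$ is denoted by
$v(\Sc)$.

The language $\AC$ consists of the pairs of division-free circuits with
$v(\Sc_1)\geq v(\Sc_2)$. We use the following elementary facts.
\begin{itemize}
\item Numerators and denominators can be computed separately, without division,
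  at the cost of a constant factor in size. So an oracle for $\AC$ can test that
  a circuit never divides by zero and can find the sign of each of its values.
\item A nonzero value of a circuit of size $\ell$ has absolute value between
  $2^{-2^{O(\ell)}}$ and $2^{2^{O(\ell)}}$.
\item If $k$ and $e$ are integers of at most $\ell$ bits, then $k2^e$ has a
  circuit of size $O(\ell)$.
\item A nonsingular linear system of order $N$ can be solved, and its matrix
  inverted, by $O(N^3)$ further assignments.
\end{itemize}

A \emph{program} is a list of symmetric matrices
\[
  A_i(x)=A_{i0}+\sum_{j=1}^d x_jA_{ij},\qquad i=1,\dots,m,
\]
called \emph{blocks}. A \emph{solution} is a point $x\in\RR^d$ with
$A_i(x)\succeq0$ for all $i$. It is \emph{strict} if $A_i(x)\succ0$ for all~$i$.
A program is (strictly) \emph{feasible} if it has a (strict) solution. In a
\emph{2-program} all blocks have order two. A scalar inequality $f\geq0$ is
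written as $\diag(f,f)\succeq0$, and a linear equation as two inequalities.

A 2-program is \emph{succinct of size $n$} if $m,d\leq n$ and its coefficients
are integers represented by a division-free circuit of size at most $n$. After
clearing denominators, a 2-program written in binary is a succinct program of
polynomial size.

\subsection{The complexity of the feasibility problems}

\textbf{Problem \SDFP.} Given a program with rational coefficients in binary,
decide whether it is feasible.

\textbf{Problem \SDFPtwo.} The same question for 2-programs.

\textbf{Problem \MSDFPtwo.} The same question for 2-programs in which some
marked variables must take values in $\{0,1\}$.

\medskip

The problem \SDFPtwo{} is equivalent to second-order cone feasibility. Indeed,
$\left(\begin{smallmatrix}u&v\\v&w\end{smallmatrix}\right)\succeq0$ iff
$\sqrt{(u-w)^2+4v^2}\leq u+w$. Conversely, $\sqrt{\sum_j y_j^2}\leq t$ iff there
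are $z_j$ with $\sum_j z_j\leq t$ and
$\left(\begin{smallmatrix}t&y_j\\y_j&z_j\end{smallmatrix}\right)\succeq0$ for
all $j$.

All reductions below are polynomial-time many-one reductions.

\begin{thm}\label{hard}
Every language in $\P^{\AC}$ is reducible to \SDFPtwo. Every language in
$\P^{\SDFP}$ is reducible to \SDFP.
\end{thm}

\begin{thm}\label{circuits}
There is a polynomial $p$ such that every strictly feasible succinct 2-program
of size $n$ has a strict solution represented by a circuit of size at most
$p(n)$.
\end{thm}

\begin{thm}\label{upper}
$\SDFPtwo\in\NP^{\AC}\cap\coNP^{\AC}$. The same holds for the feasibility of
succinct 2-programs.
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
\item $\NP^{\SDFPtwo}=\NP^{\AC}$. Moreover, $\SDFPtwo\in\NP$ iff $\AC\in\NP$.
\item \MSDFPtwo{} is complete for $\NP^{\AC}$.
\item \SDFPtwo{} and \MSDFPtwo{} belong to $\PP^{\PP}$.
\end{enumerate}
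\end{cor}

Only the last item depends on the preprint~\cite{Mei}.

\subsection{A bound on solutions}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm.
Logarithms are binary. We need one fact from real algebraic geometry; see
\cite[Theorem~4 and Remark~1]{BR}.

\begin{st}\label{ball}
There is an absolute constant $c$ with the following property. Suppose that a
finite system of inequalities $f_i\geq0$ has a solution in $\RR^k$, where the
$f_i$ have degree at most four and integer coefficients of at most $\kappa$
bits. Then it has a solution of norm at most $2^{\kappa2^{ck}}$.
\end{st}

The coefficients of a succinct program of size $n$ have $O(2^n)$ bits. So for
such programs the bound has the form $2^{2^{\poly(n)}}$. Here and below
$\poly(n)$ stands for a polynomial that does not depend on the program.

\section{Reduction of oracle computations to \SDFPtwo}\label{red}

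The reduction in~\cite{TV} passes through Ramana's extended dual, which has
large blocks. The ordinary dual is enough. A similar use of duality, to express
doubly exponential constants, appears in~\cite{BLS}.

\begin{lemma}\label{base}
Both $\AC$ and its complement are reducible to \SDFPtwo.
\end{lemma}

\begin{proof}
For integers, $v(\Sc_1)<v(\Sc_2)$ iff $v(\Sc_2)\geq v(\Sc_1)+1$. So the
complement of $\AC$ is reducible to $\AC$, and it suffices to treat $\AC$.

By \cite[Theorem~3]{TV}, $\AC$ is reducible to the comparison of two circuits
over the basis $\{+,\,x\mapsto x^2/2\}$. Following~\cite{TV}, attach to such a
circuit $\Sc=s_0,\dots,s_\ell$ the problem of minimizing $x_\ell$ subject to
$x_0\geq1$ and
\[
  x_i\geq x_j+x_k\ \text{ if } s_i:=s_j+s_k,\qquad
  \begin{pmatrix}2x_i&x_j\\x_j&1\end{pmatrix}\succeq0\ \text{ if } s_i:=s_j^2/2.
\]
By induction, every solution has $x_i$ at least the value of $s_i$, and these
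values form a solution. So the minimum is $v(\Sc)$.

Choosing the $x_i$ large enough one after another gives a strict solution. Hence
the ordinary dual problem attains its maximum, which also equals $v(\Sc)$
\cite[Theorem~2.4.1]{BN}. The dual has one positive semidefinite matrix variable
for each block, of the same order, and its other constraints are linear
equations.

Now join the dual constraints for $\Sc_1$ and the primal constraints for
$\Sc_2$. Require that the dual objective be at least the primal objective. This
2-program is feasible iff $v(\Sc_1)\geq v(\Sc_2)$.
\end{proof}

The next lemma is a convex version of the familiar proof that $\NP\cap\coNP$ is
closed under Turing reductions.

\begin{lemma}\label{closure}
Let a language $L$ and its complement be reducible to \SDFPtwo. Then every
language in $\P^L$ is reducible to \SDFPtwo, and every language in $\NP^L$ is
reducible to \MSDFPtwo. The assertion about $\P^L$ also holds with \SDFP{} in
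place of \SDFPtwo{} throughout.
\end{lemma}

\begin{proof}
From an input of a polynomial-time oracle machine we can build an equivalent
Boolean circuit with NOT gates, AND gates and $L$-gates. Introduce a real
variable for each wire. We replace each gate by constraints with the following
property: if the inputs of the gate are in $\{0,1\}$, then the constraints can
be satisfied, and they force the correct output.

For NOT use $c=1-a$. For AND use $0\leq c\leq a$, $c\leq b$ and $c\geq a+b-1$.

We also need the product $y=cx$ of a bit $c$ and a real variable $x$. For
$c\in\{0,1\}$ this equality holds iff there are $w,w'$ with
\begin{equation}\label{product}
  \begin{pmatrix}c&y\\y&w\end{pmatrix}\succeq0,\qquad
  \begin{pmatrix}1-c&x-y\\x-y&w'\end{pmatrix}\succeq0.
\end{equation}

Consider an $L$-gate with input $z\in\{0,1\}^q$. The reduction gives a program
with integer coefficients $A^z_{ij}$ that is feasible iff $z\in L$. Pad it with
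zeros so that the number of variables, the number and orders of the blocks, and
the bit length of the coefficients depend only on $q$. Write each coefficient as
a difference of two nonnegative integers. Their bits are computed from $z$ by
polynomially many NOT and AND gates. Using these gates and~\eqref{product}, we
can express the conditions
\[
  \beta A^z_{i0}+\sum_j x_jA^z_{ij}\succeq0\quad\text{for all } i
\]
in new real variables $\beta$ and $x$. Do the same for the complement of $L$,
with $1-\beta$ in place of $\beta$ and with new variables $x'$. Finally, require
$0\leq\beta\leq1$.

If $\beta>0$, then $x/\beta$ solves the first program, so $z\in L$. Likewise
$\beta<1$ implies $z\notin L$. So $\beta$ must be the correct output of the
gate. This value is attained: take a solution of the program that is feasible
and set the variables of the other one to zero.

Fix the input wires and require the output wire to equal~1. By induction over
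the gates, the whole program is feasible iff the machine accepts. For a
nondeterministic machine, mark the wires that carry its guesses as 0/1
variables. All the auxiliary blocks have order at most two.
\end{proof}

The first part of Theorem~\ref{hard} follows from Lemmas~\ref{base}
and~\ref{closure}. The second follows from Lemma~\ref{closure} and Ramana's
theorem~\cite{Ra} that the complement of \SDFP{} is reducible to \SDFP.

\section{The proof of Theorem \ref{circuits}}\label{short}

We have to show only that a short circuit exists. So the construction may use
the unknown solution to choose polynomially many constants, provided that each
of them has a short circuit.

At the analytic centre each block is described by two pivots and one Cholesky
multiplier. A few leading digits of the pivots will suffice. The multipliers may
be needed to exponentially many digits, and these digits have to be computed.

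\subsection{The centre and its scaling}

Take a strictly feasible succinct 2-program of size $n$. We may assume
$m,d\geq1$. Write
\[
  \tau A_{i0}+\sum_j x_jA_{ij}=\begin{pmatrix}u_i&v_i\\v_i&w_i\end{pmatrix},
\]
so that $u,v,w$ are vectors of linear forms in $(x,\tau)\in\RR^{d+1}$. Products
and quotients of vectors are taken coordinatewise, and $\one$ is the all-ones
vector in $\RR^m$.

Apply Statement~\ref{ball} to the system $\lambda\geq0$,
$\lambda u_i(x,1)\geq1$, $\lambda\det A_i(x)\geq1$ in the variables
$(x,\lambda)$. It gives an integer $B=2^{2^{\poly(n)}}$ and a strict solution
$x^\circ$ with $|x^\circ|\leq B-1$ and $\det A_i(x^\circ)\geq1/B$ for all $i$.

Append the blocks $\diag(B-x_j,B+x_j)$ for $j=1,\dots,d$. From now on $m$ counts
these blocks too. The set of solutions is now compact, and the map
$(x,\tau)\mapsto(u,v,w,\tau)$ is injective.

Let $x^*$ maximize $\prod_i\det A_i(x)$ over the solutions. The maximum is at
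least $B^{-m}$, so $x^*$ is strict. The gradient of $\sum_i\ln\det A_i(x)$
vanishes at $x^*$, that is, $\sum_i\tr(A_i(x^*)^{-1}A_{ij})=0$ for $j\geq1$.
Therefore, for all $(x,\tau)$,
\begin{equation}\label{centre}
  \sum_i\tr\left(A_i(x^*)^{-1}
  \begin{pmatrix}u_i&v_i\\v_i&w_i\end{pmatrix}\right)=2m\tau.
\end{equation}

Let $u^*,v^*,w^*$ be the values of $u,v,w$ at $(x^*,1)$, and put
\[
  a=v^*/u^*,\qquad s^*=w^*-a^2u^*.
\]
All entries of the blocks at $x^*$ are bounded in absolute value by some
$H=2^{2^{\poly(n)}}$ with $H\geq B$. Each determinant is at most $H^2$, so each
is at least $B^{-m}H^{-2m}\geq H^{-3m}$. Hence all $u_i^*$ and $s_i^*$ lie in
$[H^{-3m-1},H]$.

Set $\eta=1/(16m)$. There are positive numbers $\alpha_i,\beta_i$ of the form
$k2^e$, with $k$ and $e$ of $\poly(n)$ bits, such that $\alpha_i^2u_i^*$ and
$\beta_i^2s_i^*$ lie in $[1,1+\eta]$. Multiply the $i$th block on both sides by
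$\diag(\alpha_i,\beta_i)$. This preserves the strict solutions
and~\eqref{centre}. The new coefficients are rational and have a circuit of size
$\poly(n)$. Keeping the same notation for the scaled program, we have
\begin{equation}\label{scaled}
  1\leq u_i^*,\,s_i^*\leq1+\eta,\qquad |a|\leq2^{t_0}
  \quad\text{for an integer } t_0=2^{\poly(n)}.
\end{equation}

For $b\in\RR^m$ put
\[
  v_b=v-bu,\qquad w_b=w-2bv+b^2u.
\]
The vectors $u,v_b,w_b$ list the entries of the blocks after the congruences
$X\mapsto G_iXG_i^\top$, where
$G_i=\left(\begin{smallmatrix}1&0\\-b_i&1\end{smallmatrix}\right)$. For $b=a$
the blocks at $x^*$ become $\diag(u_i^*,s_i^*)$. So~\eqref{centre} takes the
form
\begin{equation}\label{centre2}
  \sum_i\left(\frac{u_i}{u_i^*}+\frac{(w_a)_i}{s_i^*}\right)=2m\tau.
\end{equation}

It is enough to approximate $a$.

\begin{lemma}\label{finish}
If $|a-b|\leq\eta$, then a strict solution can be computed from $b$ and the
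coefficients by $\poly(n)$ assignments.
\end{lemma}

\begin{proof}
Put $\tau=1$ and $\Phi(x)=|u-\one|^2+|v_b|^2+|w_b-\one|^2$. By the injectivity
noted above, $\Phi$ is a strictly convex quadratic function. So its minimizer
$\hat x$ is found from a nonsingular linear system.

At $x^*$ we have $v_b=(a-b)u^*$ and $w_b=s^*+(a-b)^2u^*$. Hence
\[
  \sqrt{\Phi(\hat x)}\leq\sqrt{\Phi(x^*)}
  \leq2\sqrt m\,\eta+2\eta+2\eta^2<1/3.
\]
So at $\hat x$ every transformed block has diagonal entries above $2/3$ and
off-diagonal entries of absolute value below $1/3$. It is therefore positive
definite, and so is the original block.
\end{proof}

\subsection{Critical scales}

Let $E=E_0\oplus E_1\oplus E_2$, where $E_0=E_2=\RR^m$ and $E_1=\RR^{m+1}$. Let
$N=3m+1$ be its dimension. The coordinates of $E_k$ have \emph{weight} $k$. A
subspace of $E$ is \emph{split} if it has the form $L_0\oplus L_1\oplus L_2$
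with $L_k\subseteq E_k$. For $b\in\RR^m$ and $r>0$ consider the subspace
\[
  L(b,r)=\left\{\left(u;\ \frac{v_b}{r},\frac{\tau}{r};\ \frac{w_b}{r^2}\right):
  (x,\tau)\in\RR^{d+1}\right\}\subseteq E.
\]
It has dimension $d+1$. The next lemma says that $L(a,r)$ is nearly split unless
$r$ is close to one of a few scales.

\begin{lemma}\label{scales}
There is a set $\Lambda\subset\RR$ of at most $2N+1$ points, with $0\in\Lambda$,
that has the following property. If $\dist(\log r,\Lambda)\geq T>0$, then
$L(a,r)=(I+F)L^0$ for a split subspace $L^0$ and an operator $F$ with
$\|F\|\leq N2^{-T}$.
\end{lemma}

\begin{proof}
Let the columns of an $N\times(d+1)$ matrix $M$ be a basis of $L(a,1)$. Dividing
each row of weight $k$ by $r^k$ gives a basis matrix $M_r$ of $L(a,r)$.

For a set $R$ of $d+1$ rows, let $\pi_R$ be the corresponding minor of $M$, and
let $\wt(R)$ be the sum of the weights of these rows. If $\pi_R\neq0$, the same
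minor of $M_r$ has absolute value $2^{\varphi_R(\log r)}$, where
\[
  \varphi_R(t)=\log|\pi_R|-t\wt(R).
\]
The function $\varphi=\max_R\varphi_R$ is convex and piecewise linear, with
integer slopes in $[-2N,0]$. So it has at most $2N$ breakpoints. Let $\Lambda$
consist of these and $0$.

Put $t=\log r$ and choose $R$ with $\varphi_R(t)=\varphi(t)$. Since $\varphi$ is
affine on $[t-T,t+T]$, it coincides with $\varphi_R$ on this interval. Let $R'$
be a set of rows with $\pi_{R'}\neq0$ and $\wt(R')\neq\wt(R)$. We have
$\varphi_{R'}\leq\varphi_R$ at both ends of the interval, and the slopes differ
by at least one. Hence
\begin{equation}\label{gap}
  \varphi_{R'}(t)\leq\varphi_R(t)-T.
\end{equation}

Let $Y$ be the basis matrix of $L(a,r)$ whose rows in $R$ form the identity
matrix. Index its columns by $R$. By Cramer's rule, the entry in row $j\notin R$
and column $i\in R$ is, up to sign, the ratio of the minors of $M_r$ for
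$(R\setminus\{i\})\cup\{j\}$ and for $R$. By~\eqref{gap}, its absolute value is
at most $2^{-T}$ whenever $i$ and $j$ have different weights.

Replace all such entries by zeros and call the result $Y^0$. Each column of
$Y^0$ lies in a single $E_k$, so the columns span a split subspace $L^0$. Let
$\rho$ be the restriction of a vector to the coordinates in $R$, and put
$F=(Y-Y^0)\rho$. Since $\rho Y^0=I$, we get $(I+F)Y^0=Y$. Also
$\|F\|\leq\|Y-Y^0\|\leq N2^{-T}$.
\end{proof}

In the rest of this section all constants in $O(\cdot)$ are absolute. An error
term in a matrix or vector identity is measured in $\|\cdot\|$ or $|\cdot|$. We
need the standard first-order formula for a projector.

\begin{lemma}\label{proj}
Let $P$ be the orthogonal projector onto a subspace $L$, and let
$\|F\|\leq1/4$. Then the orthogonal projector onto $(I+F)L$ equals
$P+K+K^\top+O(\|F\|^2)$, where $K=(I-P)FP$.
\end{lemma}

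\begin{proof}
Let the columns of $Q$ be an orthonormal basis of $L$, and put $Y=(I+F)Q$. Then
$\|Y^\top Y-I\|\leq9/16$, and the Neumann series gives
\[
  (Y^\top Y)^{-1}=I-Q^\top(F+F^\top)Q+O(\|F\|^2).
\]
So the projector $Y(Y^\top Y)^{-1}Y^\top$ equals
$P+FP+PF^\top-P(F+F^\top)P+O(\|F\|^2)$.
\end{proof}

\subsection{The correction step}

Away from the critical scales, the failure of $L(b,r)$ to split is caused almost
entirely by the error $a-b$. The following procedure recovers the error from
this failure. Let $J\colon\RR^m\to E_1$ be the map that appends a zero
coordinate.

\medskip

\textbf{The correction procedure.}
\begin{description}
\item[Input:] a vector $b\in\RR^m$ and a number $r\geq1$.
\item[Step 1.] Compute the orthogonal projector $\Pi$ onto $L(b,r)$. Denote its
  blocks by $\Pi_{kl}\colon E_l\to E_k$.
\item[Step 2.] Compute $f=\Pi_{00}\one$, $g=\one-\Pi_{22}\one$ and
  $C=J^\top\Pi_{11}J$.
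\item[Step 3.] Compute $\Gamma=(I-C)\diag(f)+C\diag(g)$ and
  $y=J^\top\bigl(\Pi_{10}\one+\tfrac12\Pi_{12}\one\bigr)$.
\item[Step 4.] Output $b'=b+r\,\Gamma^{-1}y$.
\end{description}

The definition of $L(b,r)$ gives a basis matrix $Y$ for it, and
$\Pi=Y(Y^\top Y)^{-1}Y^\top$. So, if $\Gamma$ is invertible, the procedure takes
$O(N^3)$ assignments. It uses only $b$, $r$ and the coefficients of the scaled
program.

\begin{lemma}\label{step}
There is a positive integer $h_0=O(\log N)$ with the following property. Let
$h\geq h_0$ and $r\geq1$, and suppose that
\[
  |a-b|\leq2^{-h}r,\qquad \dist(\log r,\Lambda)\geq2h.
\]
Then $\Gamma$ is invertible and $|a-b'|\leq2^{h_0-2h}r$.
\end{lemma}

\begin{proof}
We take $h_0=\lceil2\log N\rceil+c_1$, where $c_1$ is a sufficiently large
absolute constant. Put
\[
  \eps=(a-b)/r,\qquad \theta=N2^{-2h}.
\]
Then $|\eps|$ and $N\theta$ are below any prescribed absolute constant, and
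$|\eps|^2\leq\theta$. Since $0\in\Lambda$ and $r\geq1$, we have $\log r\geq2h$,
so $N/r\leq\theta$.

By Lemma~\ref{scales}, $L(a,r)=(I+F)L^0$ with $L^0$ split and
$\|F\|\leq\theta$. The orthogonal projector $P$ onto $L^0$ is block diagonal.
Call its blocks $P_0,P_1,P_2$, and put
\begin{gather*}
  f^0=P_0\one,\qquad g^0=(I-P_2)\one,\qquad C^0=J^\top P_1J,\\
  \Gamma^0=(I-C^0)\diag(f^0)+C^0\diag(g^0).
\end{gather*}

\textbf{Claim 1.} $\Gamma=\Gamma^0+O(\sqrt m\,\theta)$ and
$y=\Gamma^0\eps+O(\sqrt m\,\theta)$.

\smallskip

Direct substitution gives
\[
  v_b=v_a+(a-b)u,\qquad w_b=w_a+2(a-b)v_a+(a-b)^2u.
\]
So $L(b,r)=S\,L(a,r)$, where
\[
  S(z_0;\ z_1,\sigma;\ z_2)=
  (z_0;\ z_1+\eps z_0,\ \sigma;\ z_2+2\eps z_1+\eps^2z_0).
\]
Let $D=\diag(\eps)$. Let $W$ be the operator whose only nonzero blocks are
$W_{10}=JD$ and $W_{21}=2DJ^\top$. Then $\|W\|\leq2|\eps|$ and
$S(I+F)=I+W+O(\theta)$.

Apply Lemma~\ref{proj} to $L(b,r)=S(I+F)L^0$. It gives
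$\Pi=P+K+K^\top+O(\theta)$ with $K=(I-P)WP$. In terms of blocks,
\begin{align*}
  \Pi_{kk}&=P_k+O(\theta),\\
  \Pi_{10}&=(I-P_1)JDP_0+O(\theta),\\
  \Pi_{12}&=2P_1JD(I-P_2)+O(\theta).
\end{align*}
The first line gives $f=f^0+O(\sqrt m\,\theta)$, $g=g^0+O(\sqrt m\,\theta)$ and
$C=C^0+O(\theta)$. All of $f,g,f^0,g^0$ have norm at most $\sqrt m$, and
$C,C^0$ have norm at most one. The estimate for $\Gamma$ follows. The other two
lines give
\[
  y=(I-C^0)Df^0+C^0Dg^0+O(\sqrt m\,\theta).
\]
Since $Df^0=\diag(f^0)\eps$ and $Dg^0=\diag(g^0)\eps$, this proves Claim~1.

\smallskip

\textbf{Claim 2.} $\|\Gamma^0-I\|\leq1/8+O(\sqrt m\,\theta)$.

\smallskip

This is the step that uses the centre and its scaling. Consider
\[
  \xi=\left(u^*;\ 0,\frac1r;\ \frac{s^*}{r^2}\right),\qquad
  \zeta=\left(\frac{\one}{r^2u^*};\ 0,-\frac{2m}{r};\ \frac{\one}{s^*}\right).
\]
The vector $\xi$ lies in $L(a,r)$, since it corresponds to $(x^*,1)$. The vector
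$\zeta$ is orthogonal to $L(a,r)$ by~\eqref{centre2}.

Put $e_0=(\one;0,0;0)$ and $e_2=(0;0,0;\one)$. By~\eqref{scaled}, both
$|\xi-e_0|$ and $|\zeta-e_2|$ are at most
$\sqrt m\,\eta+N/r\leq1/16+\theta$. By Lemma~\ref{proj}, the orthogonal
projector $P'$ onto $L(a,r)$ equals $P+O(\theta)$. Using $(I-P')\xi=0$ and
$P'\zeta=0$, we get
\begin{align*}
  |f^0-\one|&=|(I-P)e_0|\leq|(I-P')(e_0-\xi)|+O(\sqrt m\,\theta)
     \leq\tfrac1{16}+O(\sqrt m\,\theta),\\
  |g^0-\one|&=|Pe_2|\leq|P'(e_2-\zeta)|+O(\sqrt m\,\theta)
     \leq\tfrac1{16}+O(\sqrt m\,\theta).
\end{align*}
Now
\[
  \Gamma^0-I=(I-C^0)\diag(f^0-\one)+C^0\diag(g^0-\one),
\]
and $0\preceq C^0\preceq I$. Claim~2 follows.

\smallskip

For large $c_1$ the two claims give $\|\Gamma-I\|\leq1/2$. So $\Gamma$ is
invertible and $\|\Gamma^{-1}\|\leq2$. They also give
$|\Gamma\eps-y|=O(\sqrt m\,\theta)$. Therefore
\[
  |a-b'|=r\,|\Gamma^{-1}(\Gamma\eps-y)|=O(\sqrt m\,\theta r)=O(N^22^{-2h}r),
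\]
which is at most $2^{h_0-2h}r$ for large $c_1$.
\end{proof}

\subsection{Assembling the circuit}

We maintain a vector $b$, represented by the part of the circuit built so far,
and an integer $t$ such that $|a-b|\leq2^t$. Start with $b=0$ and $t=t_0$. While
$2^t>\eta$, put $T=\dist(t,\Lambda)$ and make one of the following steps.

\begin{description}
\item[Long step.] Suppose that $t>0$ and $T\geq12(h_0+1)$. Put
  $h=\lfloor T/3\rfloor$ and $r=2^{t+h}$. Then $h\geq h_0$,
  $|a-b|\leq2^{-h}r$ and $\dist(\log r,\Lambda)\geq T-h\geq2h$. By
  Lemma~\ref{step}, the correction procedure gives $b'$ with
  $|a-b'|\leq2^{t-(h-h_0)}$. Replace $b$ by $b'$ and decrease $t$ by $h-h_0$.
  Note that
  \[
    h-h_0\geq T/3-1-h_0\geq T/4.
  \]
\item[Short step.] In all other cases let $k$ be an integer vector nearest to
  $2m\,2^{-t}(a-b)$. Its entries have absolute value at most $2m$. The vector
  $b'=b+2^tk/(2m)$ satisfies $|a-b'|\leq2^{t-1}$. Replace $b$ by $b'$ and
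  decrease $t$ by one.
\end{description}

Since $0\in\Lambda$, in a long step we have $T\leq t\leq t_0$. So all the
exponents that occur have $\poly(n)$ bits, and each step adds $\poly(n)$
assignments to the circuit. It remains to count the steps.

The short steps with $t>0$ occur at distinct integers within distance
$12(h_0+1)$ of $\Lambda$. There are $O(N\log N)$ of them. There are also
$O(\log N)$ short steps with $t\leq0$.

Charge each long step to a point $\lambda\in\Lambda$ nearest to $t$, so that
$T=|t-\lambda|$. Fix $\lambda$, and recall that $t$ only decreases. Among the
steps charged to $\lambda$ with $t>\lambda$, each value of $T$ is at most $3/4$
of the preceding one. Among those with $t<\lambda$, each value of $T$ is at
least $5/4$ of the preceding one. In both cases $1\leq T\leq t_0$. So
$O(\log t_0)$ long steps are charged to $\lambda$, and there are
$O(N\log t_0)=\poly(n)$ long steps in all.

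We have obtained a circuit of size $\poly(n)$ for a vector $b$ with
$|a-b|\leq\eta$. Lemma~\ref{finish} completes the proof of
Theorem~\ref{circuits}.\qed

\section{The proof of Theorem \ref{upper}}\label{cert}

Strict feasibility of succinct 2-programs is in $\NP^{\AC}$. Indeed, guess a
circuit of the size allowed by Theorem~\ref{circuits}. Use the oracle to check
that it never divides by zero, and that at the point it represents every block
has a positive diagonal and a positive determinant.

We now reduce both infeasibility and feasibility to strict feasibility. Let $\A$
be a succinct 2-program of size $n$ with blocks $A_i(x)$. A block is positive
semidefinite iff its diagonal entries and its determinant are nonnegative. So
Statement~\ref{ball} gives an integer $B=2^{2^{\poly(n)}}$ such that, if $\A$ is
feasible, it has a solution in the interior of the box $X=[-B,B]^d$.

Write $\langle Z,A\rangle=\tr(ZA)$. Let $\D$ be the following system in
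symmetric matrices $Z_1,\dots,Z_m$ of order two and reals $y_1,\dots,y_d$:
\begin{gather*}
  Z_i\succ0,\qquad y_j>\pm\sum_i\langle Z_i,A_{ij}\rangle,\\
  \Delta:=-\sum_i\langle Z_i,A_{i0}\rangle-B\sum_jy_j>0.
\end{gather*}
It describes the strict solutions of a succinct 2-program of size $\poly(n)$.

\medskip

\textbf{Claim 1.} $\A$ is infeasible iff $\D$ has a solution.

\begin{proof}
Every solution of $\D$ satisfies
\begin{equation}\label{sep}
  \sum_i\langle Z_i,A_i(x)\rangle\leq-\Delta\qquad\text{for all }x\in X.
\end{equation}
So if $\D$ has a solution, then $\A$ has no solution in $X$ and is infeasible.

Conversely, let $\A$ be infeasible. The compact convex set
$\{(A_i(x))_i:x\in X\}$ does not meet the closed self-dual cone of tuples of
positive semidefinite matrices. Strict separation gives matrices $Z_i\succeq0$
with
\[
  \max_{x\in X}\sum_i\langle Z_i,A_i(x)\rangle
  =\sum_i\langle Z_i,A_{i0}\rangle
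   +B\sum_j\Bigl|\sum_i\langle Z_i,A_{ij}\rangle\Bigr|<0.
\]
Add a small positive multiple of $I$ to each $Z_i$, and take each $y_j$ slightly
larger than the $j$th absolute value. This gives a solution of $\D$.
\end{proof}

Suppose that $\A$ is infeasible. By Claim~1 and Theorem~\ref{circuits}, $\D$ has
a solution represented by a circuit of size $\poly(n)$. For this solution the
positive number $\Delta/\sum_i\tr Z_i$ also has a circuit of size $\poly(n)$.
Hence
\begin{equation}\label{margin}
  H\Delta>\sum_i\tr Z_i
\end{equation}
for an integer $H=2^{2^{\poly(n)}}$ that depends only on $n$. Now, for an
arbitrary $\A$ of size $n$, let $\Rc$ be the system
\[
  HA_i(x)+I\succ0\quad(i=1,\dots,m),\qquad -B<x_j<B\quad(j=1,\dots,d).
\]
It too describes the strict solutions of a succinct 2-program of size
$\poly(n)$.

\medskip

\textbf{Claim 2.} $\A$ is feasible iff $\Rc$ has a solution.

\begin{proof}
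A solution of $\A$ in the interior of $X$ satisfies $\Rc$. Suppose that $\A$ is
infeasible and that $x$ satisfies $\Rc$. Take the solution of $\D$ chosen above.
By~\eqref{sep} and~\eqref{margin},
\[
  0<\sum_i\langle Z_i,HA_i(x)+I\rangle\leq-H\Delta+\sum_i\tr Z_i<0,
\]
a contradiction.
\end{proof}

The numbers $B$ and $H$ are obtained by repeated squaring. So $\D$ and $\Rc$ can
be written down in polynomial time, and Theorem~\ref{upper} follows from the two
claims.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{upper}, a nondeterministic machine with oracle $\AC$ can guess
and verify the answers of an \SDFPtwo{} oracle. So
$\NP^{\SDFPtwo}\subseteq\NP^{\AC}$, and Lemma~\ref{base} gives the reverse
inclusion. If $\SDFPtwo\in\NP$, then $\AC\in\NP$ by Lemma~\ref{base}. If
$\AC\in\NP$, then $\AC\in\NP\cap\coNP$, because its complement is reducible to
it. In that case $\SDFPtwo\in\NP^{\AC}=\NP$. This proves item~1.

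To decide \MSDFPtwo{} in $\NP^{\AC}$, guess the 0/1 variables and apply
Theorem~\ref{upper}. Hardness follows from Lemmas~\ref{base} and~\ref{closure}.
This proves item~2.

Finally, the equality $\PP^{\BPP}=\PP$ of~\cite{KSTT} holds relative to every
oracle. With the first bound in~\eqref{known} it gives
$\NP^{\AC}\subseteq\PP^{\BPP^{\PP}}=\PP^{\PP}$, which proves item~3.
\end{proof}

\section{Open questions}\label{open}

The question of Tarasov and Vyalyi is still open for larger blocks, even for
order three. The argument of Section~\ref{cert} does not depend on the order of
the blocks, so it would be enough to extend Theorem~\ref{circuits}. The obstacle
is Claim~2 in the proof of Lemma~\ref{step}. There the primal vector $\xi$
controls the first pivot of each block, and the dual vector $\zeta$ controls the
last. A block of order three has a middle pivot that neither of them controls.

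Is $\SDFPtwo\in\P^{\AC}$? By Theorem~\ref{hard}, it would then be complete for
this class. The programs that~\cite{BLS} attaches to simple stochastic games
have blocks of order two and doubly exponential coefficients. So a deterministic
algorithm for succinct 2-programs would also put these games in $\P^{\AC}$,
which to our knowledge is open.

Finally, is $\AC\in\NP$? By Corollary~\ref{cor}, this is now the same as asking
whether exact second-order cone feasibility is in \NP.

\end{document}
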